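\documentclass[12pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage[OT2,T1]{fontenc}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Rank}{Rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Sel}{Sel}
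\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\begin{document}

\title[Hyperelliptic curves of any fixed rank up to the genus]{Infinitely many hyperelliptic curves of any genus and any fixed rank up to the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field, $g\geq 2$ and $1\leq r\leq g$. We prove that infinitely many hyperelliptic curves of genus $g$ over $K$ have an absolutely simple Jacobian of rank exactly $r$ over $K$. In fact, such curves are Zariski dense in the moduli space of hyperelliptic curves of genus $g$.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth, projective, geometrically irreducible curve over a number field $K$. By the Mordell--Weil theorem, the group $\Jac(C)(K)$ has finite rank. It is comparatively easy to write down families of curves whose Jacobians have many independent points. It is much harder to show that infinitely many members have no further independent points.

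Following \cite{KM25}, let $\mathcal{R}(K,g)$ be the set of integers that occur as $\Rank(\Jac(C)(K))$ for infinitely many non-isomorphic hyperelliptic curves $C/K$ of genus $g$. Koymans and Morgan \cite{KM25} proved that $1\in\mathcal{R}(K,g)$ for all $K$ and $g$. Gajovi\'c and Park \cite{GP25} proved that $0,1,2\in\mathcal{R}(K,g)$ for all $K$ and all $g\geq 2$. Our main result replaces $2$ by $g$.

\begin{theorem}\label{thm:main}
Let $K$ be a number field, $g\geq 2$ and $1\leq r\leq g$. The hyperelliptic curves $C/K$ of genus $g$ whose Jacobian $J$ satisfies
\[
\Rank(J(K))=r,\qquad \End(J_{\overline K})=\Z,\qquad \Sha(J/K)[2]=0
\]
are Zariski dense in the moduli space $\mathcal{H}_g$ of hyperelliptic curves of genus $g$.
\end{theorem}

Together with the known case of rank zero, this gives
\[
\{0,1,\ldots,g\}\subseteq\mathcal{R}(K,g).
\]
The theorem is new even for $r=2$: the curves of rank two in \cite{GP25} have an extra involution, so their Jacobians split and they lie in a proper closed subset of $\mathcal{H}_g$.

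\subsection{Motivation}
For elliptic curves, Zywina \cite{Zyw26} obtained the ranks $0,\ldots,4$ over every number field. Over $\Q$, Gajovi\'c and Park also obtained all ranks up to $11$ in genus two, up to $4$ in genus three and four, and up to $3$ in genus five and six. These results start from computed examples and use split Jacobians. Theorem~\ref{thm:main} does not contain those of them with $r>g$.

Ranks that grow linearly with $g$ are familiar as lower bounds. Shioda \cite{Shi98} constructed families of curves of rank at least $4g+7$. Chen, Im, Miller and Pradhan \cite{CIMP26} realise every rank from $3$ to $4g+4$ by hyperelliptic curves over $\Q(T)$. Specialising such a family gives no upper bound for the rank, and upper bounds are the subject of this article.

\subsection{Our strategy}
We use the curves
\[
y^2=F(x)G(x),\qquad G=F+h\Pi,
\]
where $F$ has degree $g+1$, $h$ is a constant, and $\Pi$ is a fixed polynomial of degree $g$ with $r$ irreducible factors. Each factor of $\Pi$ gives a point on the Jacobian. A $2$-descent involves the class groups and units of the fields defined by $F$ and $G$, and these fields vary. The pair $(F,G)$ is very special, but \textbf{each of the two polynomials is generic on its own}. We can therefore control each field with high probability by the geometry of numbers.

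This says nothing about how the two fields interact. To deal with that, we consider many shifts $F+h\Pi$ at once. Each shift has a double root modulo some auxiliary primes, and its partner determines whether the resulting nodes of the curve are split. A pigeonhole argument finds two shifts, each of which gives the other the splitting behaviour that it needs.

Several ingredients come from earlier work. Lowering a Selmer rank by changing one local condition is a method of Mazur and Rubin \cite{MR10}; it is used at multiplicative places by Harpaz \cite{Har19} and in \cite{KM25}. The passage from ideal classes to pairs of symmetric matrices is due to Bhargava \cite{Bha04} and Wood \cite{Woo14}, and was applied to class groups in \cite{HSV18,Sia20}. The version that we use is closest to that of Swaminathan \cite{Swa20}; see \cite{BSS21} for large leading coefficients. We need only upper bounds, but over any number field and along prime values, so we prove them directly.

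\smallskip
\noindent\textbf{Notation.} Put $n=g+1\geq3$, $m=\lfloor n/2\rfloor$ and $d=[K:\Q]$. A finite place $v$ has valuation ring $\Oh_v\subset K_v$ and residue field $\mathbb{F}_v$ of order $q_v$. We write $\|a\|$ for the largest absolute value of a conjugate of $a$. For a separable polynomial $f$, put $L_f=K[x]/(f)$ and $L_{f,v}=L_f\otimes K_v$, and let $\theta$ be the class of $x$. We abbreviate $L^\times/L^{\times2}$ to $L^\times/2$. An element or ideal is \emph{even at $v$} if it has even valuation at every prime above $v$. Isotropy refers to the product of the Hilbert symbols.

\subsection{Brief summary of the content of the article}
Section~\ref{sec:descent} contains the facts about descent that we need. Section~\ref{sec:count} contains the counting results. We construct the curves and prove Theorem~\ref{thm:main} in Section~\ref{sec:construction}. Section~\ref{sec:question} says what remains open.

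\section{Descent on the curves $y^2=F(x)G(x)$}\label{sec:descent}

\subsection{The descent map}
Let $F,G\in K[x]$ have degree $n$ and the same leading coefficient, with $f=FG$ separable. The curve $C\colon y^2=f(x)$ has genus $g$ and two rational points $\infty_\pm$. Let $J$ be its Jacobian. We recall the following from \cite{PS97}; it also holds over each $K_v$. There is a homomorphism
\[
\delta\colon J(K)\to L_f^\times/K^\times L_f^{\times2},\qquad \sum n_PP\mapsto\prod(x(P)-\theta)^{n_P},
\]
where the divisor avoids the Weierstrass points and $\infty_\pm$ contribute $1$. It is unchanged by fractional linear substitutions in $x$. Let $\Phi=\mu_2(L_f\otimes\overline K)$, and let $\Phi_0$ be the kernel of the norm on $\Phi$. Then $J[2]=\Phi_0/\mu_2$, and the Weil pairing is induced by the self-duality of $\Phi$. The map $\delta$ is the Kummer map followed by
\[
\iota\colon H^1(K,J[2])\to H^1(K,\Phi/\mu_2)\supseteq L_f^\times/K^\times L_f^{\times2}.
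\]
The kernel of $\iota$ is generated by the Kummer class of $\infty_+-\infty_-$.

Let $U_v\subseteq L_{f,v}^\times/2$ be the preimage of $\delta(J(K_v))$. Let $\Sel(f)$ be the group of classes in $L_f^\times/K^\times L_f^{\times2}$ whose representatives lie in $U_v$ for all $v$.

\begin{lemma}\label{lem:descent}
\begin{enumerate}
\item[(a)] The group $U_v$ is isotropic. It is locally constant in $(F,G)$, when nearby algebras are identified by matching nearby roots.
\item[(b)] If $F$ and $G$ have Galois group $S_n$, then $\dim_{\mathbb{F}_2}\delta(J(K))=\Rank(J(K))$.
\item[(c)] If $\Sel(f)=\delta(J(K))$, then $\Sha(J/K)[2]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $k=K$ or $K_v$, the sequence $0\to J[2]\to\Phi/\mu_2\to\mu_2\to0$ gives
\begin{equation}\label{eq:dim}
\dim\delta(J(k))=\dim J(k)/2J(k)-\dim J(k)[2]+\dim H^0(k,\Phi/\mu_2)-1.
\end{equation}

(a) An element of $U_v$ has square norm, so it lifts to $H^1(K_v,\Phi_0)$. The image of the lift in $H^1(K_v,J[2])$ is a Kummer class. Kummer classes pair trivially by Tate duality, which proves isotropy. By \eqref{eq:dim}, the order of $U_v$ depends only on the Galois action on the roots. Divisors giving generators of $U_v$ deform to nearby curves with the same square classes. Hence $U_v$ is locally constant.

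(b) The group $H^0(K,\Phi/\mu_2)$ consists of the Galois-stable unordered partitions of the roots into two sets. As $S_n$ is primitive and $n\geq3$, the two sets cannot be interchanged. So this group has order two, and we apply \eqref{eq:dim}.

(c) The image under $\iota$ of a $2$-Selmer class lies in $\Sel(f)$, because its obstruction in $\mathrm{Br}(K)$ vanishes locally everywhere. The kernel of $\iota$ consists of Kummer classes.
\end{proof}

\subsection{Local conditions}
For $\xi\in L_{f,v}$, we write $\xi_i$ for its value at a root $\theta_i$ of $f$.

\begin{lemma}\label{lem:local}
Let $v$ be an odd finite place, and let $y^2=f(x)$ be any model of $C$ of degree $2n$ over $\Oh_v$ with unit leading coefficient. Up to a factor in $K_v^\times$, every class in $U_v$ is represented by an element $\xi$ with the following properties.
\begin{enumerate}
\item[(a)] The product of the $\xi_i$, over all roots in one residue class, has even valuation. In particular, $\xi$ has even valuation at every prime at which the order $\Oh_v[\theta]$ is maximal.
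\item[(b)] Suppose that $\theta_1,\theta_2\in\Oh_v$ are congruent to each other and to no other root. Let $w$ be the value of $f/((x-\theta_1)(x-\theta_2))$ at $\theta_1$. If $w$ is a square, then so is $\xi_1\xi_2$. If $w$ is not a square and $v(\theta_1-\theta_2)$ is even, then $v(\xi_1)$ and $v(\xi_2)$ are even.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat $\xi=\Nm_{k/K_v}(x_0-\theta)$, where $k/K_v$ is finite, $(x_0,y_0)\in C(k)$ and $y_0\neq0$. If $x_0$ is not integral, then $x_0-\theta$ is $x_0$ times a square, which contributes only to the factor in $K_v^\times$. So let $x_0$ be integral.

For (a), work over the maximal unramified extension. Let $f_1$ be the monic factor of $f$ belonging to the residue class. Either $f_1(x_0)$ is a unit or it has the valuation of $y_0^2$, and we take norms. If the order is maximal there, then $f_1$ defines a totally ramified field extension, whose norm preserves normalised valuations.

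For (b), if $x_0\not\equiv\theta_1$, then $x_0-\theta_1$ and $x_0-\theta_2$ are congruent units and there is nothing to prove. Otherwise their product lies in $wk^{\times2}$, which gives the first claim. Now let $w$ be a non-square in $K_v$. If it is a square in $k$, then the residue degree is even, so all norms have even valuation. If it is not, then $(x_0-\theta_1)/(x_0-\theta_2)$ is not a principal unit. The smaller of the two valuations is then that of $\theta_1-\theta_2$. This is even, and so is their sum.
\end{proof}

\subsection{Twins and signs}\label{subsec:twins}
We say that $F$ has a \emph{twin} at an odd place $v$ if its leading coefficient is a unit, its roots $\theta_1,\ldots,\theta_n$ lie in $\Oh_v$, $v(\theta_1-\theta_2)=2$, and all other differences of roots are units. By Hensel's lemma, this depends only on $F$ modulo $v^5$. In $L_{F,v}^\times/2$, put
\[
\cL_v^+=\{\alpha:\alpha_1=\alpha_2,\ v(\alpha_i)\text{ even for }i\geq3\},\qquad
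\cL_v^-=\{\alpha: v(\alpha_i)\text{ even for all }i\}.
\]
Both groups are isotropic and contain the image of $\Oh_v^\times$. Any element of $\cL_v^+\setminus\cL_v^-$ pairs non-trivially with any element of $\cL_v^-\setminus\cL_v^+$.

Let $S$ and $T$ be disjoint finite sets of places, where $S$ contains the archimedean and $2$-adic ones. Let $F$ be irreducible, with a twin at each $v\in T$. For $\eps\in\{\pm\}^T$, let $\Sigma(F,\eps)$ be the group of $\alpha\in L_F^\times/2$ that are even outside $S\cup T$ and lie in $\cL_v^{\eps_v}$ for $v\in T$. By Hilbert reciprocity, its image in $W_F=\prod_{v\in S}L_{F,v}^\times/2$ is isotropic.

\begin{definition}
The polynomial $F$ is \emph{$T$-rigid} if every $\alpha\in L_F^\times/2$ that is even outside $S$, and has $\alpha_1=\alpha_2$ at each $v\in T$, comes from $\Oh_{K,S}^\times$. For a subgroup $\cI\subseteq W_F$, we say that $\eps$ \emph{solves} $(F,\cI)$ if every element of $\Sigma(F,\eps)$ with image in $\cI$ comes from $\Oh_{K,S}^\times$.
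\end{definition}

\begin{lemma}\label{lem:signs}
If $F$ is $T$-rigid and $\cI$ is isotropic, then some $\eps$ solves $(F,\cI)$.
\end{lemma}

\begin{proof}
Let $\Sigma_\eps$ be the finite group of elements of $\Sigma(F,\eps)$ with image in $\cI$. Choose $\eps$ to minimise its order. Suppose that $\alpha\in\Sigma_\eps$ does not come from $\Oh_{K,S}^\times$. By rigidity, $\alpha\notin\cL_v^+\cap\cL_v^-$ for some $v\in T$. Let $\eps'$ differ from $\eps$ only at $v$. Any $\alpha'\in\Sigma_{\eps'}$ pairs trivially with $\alpha$ over $S$ and at every other place except possibly $v$. By reciprocity it does so at $v$ too, so $\alpha'\in\cL_v^+\cap\cL_v^-$. Thus $\Sigma_{\eps'}\subseteq\Sigma_\eps\setminus\{\alpha\}$, a contradiction.
\end{proof}

\section{Counting polynomials}\label{sec:count}

\subsection{The setting}\label{subsec:setting}
We fix the following \emph{primary data}.
\begin{itemize}
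\item A separable polynomial $\Pi=\Pi_1\cdots\Pi_r$ of degree $g$. The $\Pi_j\in\Oh_K[x]$ are monic and irreducible, and linear for $j<r$. Let $\beta_j$ be a root of $\Pi_j$, let $E_j=K(\beta_j)$, and let $\rho(v)$ be the number of roots of $\Pi$ in $\mathbb{F}_v$.
\item A finite set of places $S$ such that $\Oh_{K,S}$ is principal. It contains the archimedean places, the divisors of $2\disc\Pi$, and all places whose residue characteristic is below a sufficiently large constant depending only on $K$ and $n$.
\item An ideal $\fm$ whose prime factors are the finite places of $S$, and $S$-units $\kappa_j\in\Oh_{E_j}$.
\end{itemize}
\textbf{Implied constants depend only on the primary data.}

Next, let $Q\geq1$. Let $S'$ be a finite set of places outside $S$ that contains all $v\notin S$ with $q_v\leq Q$, and put $\fq=\prod_{v\in S'}v^5$. The real parameter $P$ is always sufficiently large in terms of everything else. Put $Z=P^\eta$, where $\eta>0$ is small in terms of the primary data. Let $p\equiv1\pmod{\fm\fq}$ be a prime element whose conjugates have absolute values in $[P/2,2P]$; it exists by Theorem~\ref{thm:coleman} below. Let $\cA$ be a set of non-zero residues modulo $p$, whose density stays bounded away from zero as $P\to\infty$.

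We consider polynomials
\[
F=p^2x^n+a_1x^{n-1}+\cdots+a_n\in\Oh_K[x],\qquad \|a_k\|\leq8P^2Z^k,\qquad a_1\bmod p\in\cA,
\]
which we call \emph{standard}. Put
\[
X=P^{2n}Z^{n(n+1)/2},\qquad
\cN=\frac{\#\cA}{q_p}\cdot\frac{X^d}{(\Nm\fq)^n(\log P)^r}\prod_{v\in S'}\Big(1-\frac{\rho(v)}{q_v}\Big)^{-1}.
\]
A quantity is \emph{negligible} if it is $O(X^dP^{-c})$ for some fixed $c>0$. It is then $o(\cN)$.

\subsection{Prime values}
We use the theorem of Duke and Coleman on prime ideals of a ray class, with norm in a short interval and Hecke angles in a small box \cite{Duk89,Col92}. The norm and the angles are local coordinates on $(E\otimes\mathbb{R})^\times$, so in terms of generators it gives the following.

\begin{theorem}\label{thm:coleman}
For every number field $E$ there are $c_E,\eta_E>0$ with the following property. Fix an invertible residue class modulo an ideal $\fa$, and a compact set $\Omega\subset(E\otimes\mathbb{R})^\times$. For $Y$ large, every cube $\mathcal{C}\subset Y\Omega$ of side at least $Y^{1-\eta_E}$ contains at least $c_E\,\mathrm{vol}(\mathcal{C})/(\varphi(\fa)\log Y)$ prime elements of degree one in the given class.
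\end{theorem}

The polynomial $x^n+x+1$ is separable and has at most one real root. Fix $0<\eta_0<1/10$ such that the same holds for all monic real polynomials of degree $n$ within $2\eta_0$ of it, coefficient by coefficient.

\begin{proposition}\label{prop:lower}
Let $F_*\in\Oh_K[x]$ be monic of degree $n$, with $F_*(\beta_j)/\kappa_j$ a unit at all primes above $\fm\fq$ for each $j$. There are $\gg\cN$ standard polynomials $F\equiv F_*\pmod{\fm\fq}$ with the following properties.
\begin{enumerate}
\item[(a)] In every embedding, $F(Zx)/(p^2Z^n)$ is within $\eta_0$ of $x^n+x+1$.
\item[(b)] The polynomials $F$ and $\Pi$ are coprime modulo every $v\notin S$, apart from $r$ distinct places $v_1,\ldots,v_r$ of norm greater than $P^{2d}$.
\item[(c)] Modulo $v_j$ they have exactly one common root. It lifts to a root $\beta\in\Oh_{v_j}$ of $\Pi_j$ with $v_j(F(\beta))=1$. It is a simple root of $F+h\Pi$ for every $h\in\Oh_K$ with $\|h\|\leq P$.
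\end{enumerate}
\end{proposition}

\begin{proof}
Write $F=(p^2x+c)\Pi+H$ with $\deg H<g$, and put $\pi_j=F(\beta_j)/\kappa_j$. Then $c\equiv a_1\pmod p$. The map $(a_k)\mapsto(c,\pi_1,\ldots,\pi_r)$ is a translate of a fixed linear isomorphism. Since $\disc\Pi$ multiplies $\prod\Oh_{E_j}$ into $\Oh_K[x]/(\Pi)$, the polynomial $F$ is integral and congruent to $F_*$ once $c$ lies in one class modulo $\fm\fq$ and each $\pi_j$ lies in one invertible class modulo $\fm\fq\disc\Pi$.

Condition (a) defines a convex body of volume $\asymp X^d$ that contains a ball of radius $\gg P^2Z$. Disjoint cubes of side $P^2$ fill at least half of it. On this body, all conjugates of $\pi_j$ have size $\asymp P^2Z^n$. Apply Theorem~\ref{thm:coleman} to each $\pi_j$ in each cube. This gives $\gg\cN$ polynomials for which every $\pi_j$ is a prime of degree one.

Let $v_j$ lie below $\pi_j$, so that $q_{v_j}\asymp(P^2Z^n)^{d\deg\Pi_j}$. All conjugates of $(F+h\Pi)'(\beta_j)$ have size $\asymp P^2Z^{n-1}$, so this number is not divisible by $\pi_j$. If $v_i=v_j$ with $i\neq j$, then $\Pi_i$ and $\Pi_j$ are both linear, and $\pi_j$ divides $F(\beta_i)-F(\beta_j)$. The same comparison of sizes excludes this.
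\end{proof}

\subsection{Most polynomials are rigid}
Let $T\subseteq S'$, and let $F$ be an irreducible standard polynomial with a twin at each $v\in T$. We call $F$ \emph{good} if it is $T$-rigid, its reduction modulo $p$ is separable, and $\Oh_v[\theta]$ is maximal for all $v\notin S\cup T\cup\{p\}$. Otherwise we call it \emph{bad}.

\begin{theorem}\label{thm:upper}
Fix a class of monic polynomials of degree $n$ modulo $\fq$, with a twin at each $v\in T$ and separable modulo each $v\in S'\setminus T$. Consider the standard $F$ in this class such that
\begin{enumerate}
\item[(i)] $F$ is irreducible, and splits completely at more than half of the places of $S$;
\item[(ii)] $F$ is coprime to $\Pi$ modulo every $v\notin S$ with $q_v\leq Z$.
\end{enumerate}
The number of bad polynomials among them is $\ll(2^{-\#T}+Q^{-1})\,\cN$.
\end{theorem}

The proof occupies the rest of this section. We use Selberg's upper bound sieve, combined with Mertens' theorem for the fields $E_j$, in the following form. Take a box in $\Oh_K^k$, with $k\leq n^2$ and sides $\gg Z^{1/2}$. Take an ideal $\fa$ prime to $S$ with $\Nm\fa\leq Z^{1/8}$. For each $v\notin S$ with $v\nmid\fa$ and $q_v\leq Z$, remove a proportion at least $\rho(v)/q_v-O(q_v^{-2})$ of the classes modulo $v$. Then, in each class modulo $\fa$, the proportion of the points of the box that survive is
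\begin{equation}\label{eq:sieve}
\ll(\log P)^{-r}\prod_{v\mid\fa}(1-\rho(v)/q_v)^{-1}.
\end{equation}

We first discard three sets of polynomials.
\begin{itemize}
\item Those that are inseparable modulo $p$. Their number is negligible.
\item Those with $v^2\mid\disc F$ for some $v\notin S\cup S'$ with $q_v\leq Z^{1/20}$. This condition has density $O(q_v^{-2})$ modulo $v^2$. By \eqref{eq:sieve} with $\fa=\fq v^2$, summed over $v$, their number is $O(\cN/Q)$.
\item The remaining ones that are squares modulo some $v\notin S\cup\{p\}$. Here $n\geq4$ is even, so $v^2\mid\disc F$ and $q_v>Z^{1/20}$. Both $a_{n-1}$ and $a_n$ are congruent modulo $v$ to elements of $\Oh_K[1/(2p)]$, of height $P^{O(1)}$, that depend only on $a_1,\ldots,a_m$. Unless $a_{n-1}$ equals the first of these, there are $O(\log P)$ choices for $v$, and each fixes $a_n$ modulo $v$. So their number is negligible.
\end{itemize}
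Let $F$ be a bad polynomial that has not been discarded, and put $L=L_F$. Above each $v\notin S$ there is a prime of $L$ with odd ramification index. Hence an element of $K^\times$ that is even in $L$ outside $S$ lies in $\Oh_{K,S}^\times K^{\times2}$. So $F$ is of one of two types.

\emph{Type I.} The order $\Oh_v[\theta]$ is not maximal for some $v\notin S\cup\{p\}$ with $q_v>Z^{1/20}$.

\emph{Type II.} The order is maximal outside $S\cup T\cup\{p\}$, but some $\alpha\notin K^\times L^{\times2}$ is even outside $S$ and has $\alpha_1\alpha_2$ a square at each $v\in T$.

\subsection{From bad polynomials to pairs of matrices}
Let $\mathfrak{D}$ be the different of $L/K$. For both types there is $\gamma\in L^\times$ such that
\begin{equation}\label{eq:gamma}
\gamma\mathfrak{D}\text{ is even outside }S,\qquad \gamma F'(\theta)\notin K^\times L^{\times2}.
\end{equation}

For type II, take $\gamma=\alpha/F'(\theta)$. Outside $S\cup T\cup\{p\}$, the element $F'(\theta)$ generates $\mathfrak{D}$. The extension is unramified above $T$ and $p$. The valuations of $F'(\theta)$ are $0$ or $2$ above $T$, and $0$ or $4-2n$ above $p$. This proves \eqref{eq:gamma}. Moreover,
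\begin{equation}\label{eq:gammaT}
-\gamma_1\gamma_2\text{ is a square at each }v\in T.
\end{equation}

For type I, Hecke's theorem that the class of the different is a square \cite[Theorem 176]{Hec81} gives a $\gamma$ with the first property. We may multiply it by any class that is even outside $S$. By Poitou--Tate duality, these classes have a maximal isotropic image in $W_F$. Its dimension is the number of places of $L$ above $S$, which exceeds $2\#S$ by (i). The image of $K^\times$ has dimension at most $2\#S$. So we can also arrange the second property.

Choose a fractional ideal $I$ of $L$ such that $\gamma I^2\mathfrak{D}$ is integral, squarefree and supported above $S$. On $I$ we have two symmetric $\Oh_K$-valued forms,
\[
A(\xi,\zeta)=\Tr_{L/K}(\gamma\xi\zeta),\qquad B(\xi,\zeta)=\Tr_{L/K}(p^2\theta\gamma\xi\zeta).
\]
The form $A$ is unimodular outside $S$. For the norm $\max_\sigma|\sigma\gamma|^{1/2}|\sigma\xi|$ on $L\otimes\mathbb{R}$, the lattice $I$ has covolume $\asymp1$. Let $e_1,\ldots,e_n\in I$ be $K$-independent vectors realising the successive minima over $K$. Let $t_1\leq\cdots\leq t_n$ be these minima, rounded to powers of $2$. By Minkowski's second theorem, $\prod t_i\asymp1$, and the index of $\bigoplus\Oh_Ke_i$ in $I$ is bounded in terms of $K$ and $n$ alone. So the $e_i$ are a local basis at every $v\notin S$.

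Let $V_i$ be the $K$-span of $e_1,\ldots,e_i$, and identify $A$ and $B$ with their Gram matrices. As $\|\theta\|\ll Z$, we have
\begin{equation}\label{eq:sizes}
\|A_{ij}\|\ll t_it_j,\qquad \|B_{ij}\|\ll P^2Zt_it_j.
\end{equation}
The form $A$ cannot vanish on $V_i\times V_{n+1-i}$, so $t_it_{n+1-i}\gg1$. Since $\prod t_i\asymp1$, it follows that
\begin{equation}\label{eq:dual}
t_it_{n+1-i}\asymp1.
\end{equation}
At $p$, exactly one root of $F$ is not integral, and it has valuation $-2$. Therefore
\begin{equation}\label{eq:rankone}
B_{ij}\equiv\lambda u_iu_j\pmod{p^2},
\end{equation}
where $u\in(\Oh_K/p^2)^n$ is non-zero modulo $p$ and $\lambda$ is one of two fixed units.

\begin{lemma}\label{lem:blocks}
\begin{enumerate}
\item[(a)] Let $1\leq i<n$. If $p^2\mid B_{jk}$ for all $j\leq i$ and $k\leq n-i$, then $t_{i+1}\ll Zt_i$.
\item[(b)] If $A$ vanishes on $V_m$, then $B|_{V_m}$ has rank at least $1$ for odd $n$, and at least $2$ for even $n$.
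\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $Zt_it_{n-i}$ were small, both forms would vanish on $V_i\times V_{n-i}$. Then $V_i=V_{n-i}^\perp$ would be stable under $\theta$, whereas $F$ is irreducible. Now use \eqref{eq:dual}.

(b) Suppose not. As $\dim V_m^\perp/V_m=n-2m$, the map $\theta\colon V_m\to L/V_m$ has rank at most one. So there is $\xi\neq0$ with $\xi,\theta\xi,\ldots,\theta^{m-1}\xi\in V_m$. Then $\Tr(\gamma\xi^2\theta^i)=0$ for $i\leq2m-2$, and also for $i=2m-1$ if $n$ is odd. This covers all $i\leq n-2$. By Euler's formula, $\gamma\xi^2F'(\theta)\in K^\times$, contradicting \eqref{eq:gamma}.
\end{proof}

We may replace each $e_j$ by $e_j+\sum_{i<j}c_{ij}e_i$, with $c_{ij}\in\Oh_K$ and $\|c_{ij}\|\leq t_j/t_i$, without affecting these properties. Call the resulting pairs $(A,B)$ \emph{admissible of shape $t$}. Different bases give different pairs. Indeed, a change of basis preserving both forms commutes with $\theta$, so it is multiplication by an element of the field $L$, and it is unipotent. Each pair determines $F$, since $p^{-2}A^{-1}B$ is the matrix of $\theta$. Put
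\[
\Delta=\prod_{i<j}\max(1,t_it_j),\qquad \tau=\prod_{i\leq m}t_i^2.
\]
By \eqref{eq:sizes} and \eqref{eq:dual}, there are $\ll(\Delta/\tau)^d$ matrices $A$. Each $F$ yields $\gg\prod_{i<j}(t_j/t_i)^d\asymp(\Delta^2/\tau)^d$ pairs. Hence the number of polynomials of types I and II is
\begin{equation}\label{eq:total}
\ll\sum_t\Delta^{-d}\max_A\#\{B:(A,B)\text{ is admissible of shape }t\}.
\end{equation}

\subsection{Skew lattices}
We show that the shapes with $t_1<Z^{-1/4}$ contribute negligibly to \eqref{eq:total}. In this subsection, ``$Y$ choices'' means $O(Y^d)$ choices, and $\lesssim$ hides a factor $O(Z^{O_n(1)})$.

\subsubsection*{The range $t_1\geq P^{-1/2}$}
There are $P^2Zt_i^2$ choices for the pair $(B_{ii},u_i)$. Indeed, if $u_i$ is a unit, then $B_{ii}$ determines it up to sign. Otherwise there are $P\max(1,Zt_i^2)\leq P^2Zt_i^2$ choices. Given $u$, there are $\max(1,Zt_it_j)$ choices for $B_{ij}$. As $t_2\ll1$, the number of choices for $B$ is
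\[
X\Delta\max(Z^{-1},t_1t_2)\ll X\Delta Z^{-1/4}.
\]
There are $O((\log P)^n)$ shapes in this range, so this suffices.

\subsubsection*{The range $t_1<P^{-1/2}$}
Suppose that there are $\nu$ choices for $u$, and put $\mu=\nu/(P^{2n}\tau)$. Then there are $\lesssim\mu X\Delta$ choices for $B$. We prove that $\mu\lesssim P^{-1/4}$ and $t_1\gtrsim P^{-1}$. This suffices, because $\eta$ is small and the second bound leaves $O((\log P)^n)$ shapes. We use throughout that $\tau\geq t_1^{2m-2}t_m^2$.

Let $k$ be least with $p^2\nmid u_k$, and let $l\geq k$ be least with $p\nmid u_l$. Lemma~\ref{lem:blocks}(a) gives $t_k\lesssim t_1$.

\emph{Case $k=l$.} Since $B_{kk}\neq0$, we have $Pt_1\gtrsim1$. The $k$th row of $B$ determines $u$ up to sign. Therefore
\begin{equation}\label{eq:row}
\nu\lesssim\prod_j(P^2t_1t_j),\qquad \mu\lesssim t_1^{n-2m}(t_1/t_m)^2.
\end{equation}
We are done unless $n$ is even and $t_m\leq P^{1/8}t_1\leq P^{-3/8}$. In that case $k\leq m$, and $A$ vanishes on $V_m$. By Lemma~\ref{lem:blocks}(b) and \eqref{eq:rankone}, there are $i,j\leq m$, both different from $k$, with
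\[
B_{kk}B_{ij}-B_{ki}B_{kj}=p^2w,\qquad 0\neq w\in\Oh_K,\qquad \|w\|\lesssim P^2t_m^4\leq P^{1/2}.
\]
Thus $t_m\gtrsim P^{-1/2}$ and $t_1\gtrsim P^{-5/8}$, so every factor in the bound for $\nu$ is $\gtrsim P^{3/4}$. If $B_{ij}\neq0$, then $B_{kk}$ divides the non-zero integer $B_{ki}B_{kj}+p^2w$. If $B_{ij}=0$, then $B_{ki}$ divides $p^2w$. By the divisor bound, one entry of the row has $\lesssim1$ choices once $w$ and the other entries are known. So one factor in \eqref{eq:row} can be replaced by $P^{1/2}$, and $\mu\lesssim P^{-1/4}$.

\emph{Case $k<l$.} Now $B_{kl}$ is a non-zero multiple of $p$, so $Pt_1t_l\gtrsim1$. We determine $u$ in three steps.
\begin{itemize}
\item The entry $B_{ll}$ gives $\lesssim P^2t_l^2$ choices for $u_l$.
\item For $j<l$, the entry $B_{jl}$ is divisible by $p$ and determines $u_j$. This gives $\lesssim Pt_jt_l$ choices.
\item For $j>l$, the entry $B_{kj}$ is divisible by $p$ and determines $u_j$ modulo $p$. This gives $\lesssim P^2t_1t_j$ choices for $u_j$.
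\end{itemize}
Multiplying, and using $P^{-1}\lesssim t_1t_l$, we get
\[
\mu\lesssim P^{1-l}t_l^{\,l}t_1^{n-l}/\tau\lesssim t_1^{n-1}t_l^{2l-1}/\tau\leq t_1t_l^{2l-1}/t_m^2.
\]
If $l\leq m$, then $t_l\leq t_m\ll1$ and $l\geq2$. If $l>m$, then $B|_{V_m}$ is divisible by $p^2$, so $t_m\gtrsim1$ by Lemma~\ref{lem:blocks}(b). Also Lemma~\ref{lem:blocks}(a) then applies for $n-m\leq i<l$, so $t_l\lesssim t_{n-m}\ll1$. Either way, $\mu\lesssim t_1<P^{-1/2}$ and $t_1\gtrsim P^{-1}$.

\subsection{Balanced lattices}
Now let $t_1\geq Z^{-1/4}$. We have $\Delta\geq t_{n-1}t_n\gg1/t_1$, so $\sum_t\Delta^{-d}\ll1$. It remains to show that, for fixed $t$ and $A$, there are $\ll2^{-\#T}\cN$ admissible $B$.

Taking traces gives $\lambda u^{\mathsf T}A^{-1}u\equiv-a_1\pmod p$. So $B$ lies in one of $\ll P^{2nd}\#\cA/q_p$ classes modulo $p^2$. Fix one, and write $B=B_0+p^2B_1$ with $\|B_0\|\ll P^2$. Then $B_1$ lies in a box with sides $\asymp Zt_it_j\gg Z^{1/2}$, which contains $\asymp Z^{dn(n+1)/2}$ points.

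\subsubsection*{Type II}
We bound the density of the condition on $B$ at each $v\in S'$. Since $n\geq3$, the formulas for the orders of finite orthogonal groups give $\#O_A(\mathbb{F}_v)\leq2q_v^{n(n-1)/2}$.

Let $v\notin T$, and suppose that $F$ has $k$ irreducible factors modulo $v$. The self-adjoint operators over $\mathbb{F}_v$ with this characteristic polynomial form $2^{k-1}$ orbits under $O_A(\mathbb{F}_v)$, each with stabiliser of order $2^k$. The characteristic polynomial is a smooth map at these operators. So the density is at most $q_v^{-5n}$.

Let $v\in T$. As $I$ is an $\Oh_L$-module, $\theta$ has an orthogonal eigenbasis over $\Oh_v$. The values of $A$ on it are units in the square classes $\gamma_1,\ldots,\gamma_n$. Their product is fixed by $\det A$, so \eqref{eq:gammaT} leaves $2^{n-2}$ possibilities. For each of them, the operators are the $O_A(\Oh_v)$-conjugates of operators diagonal in one basis, with stabiliser $\{\pm1\}^n$. The conjugation map has Jacobian $\prod_{i<j}|\theta_i-\theta_j|_v$, and so has the map from roots to coefficients. Each possibility therefore has measure at most $2^{1-n}q_v^{-5n}$, and the density is at most $\frac12q_v^{-5n}$. There are only two classes of $A$ over $\Oh_v$, so this condition is defined modulo a power of $v$ that is independent of $A$ and $P$.

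For $v\notin S\cup S'$ with $q_v\leq Z$, condition (ii) shows that $p^2\beta A-B$ is invertible for each root $\beta\in\mathbb{F}_v$ of $\Pi$. A proportion at least $1/q_v$ of symmetric matrices is singular, and two of these hypersurfaces meet in codimension two. So \eqref{eq:sieve} applies to $B_1$. It gives $\ll2^{-\#T}\cN$ matrices $B$ in total.

\subsubsection*{Type I}
We adapt Ekedahl's sieve \cite{Eke91}. Call $B$ \emph{irregular at $v$} if the minimal polynomial of $A^{-1}B$ modulo $v$ has degree less than $n$. We have $I/vI\cong\Oh_L/v\Oh_L$. So, by Nakayama's lemma, a matrix of type I is irregular at some $v\notin S\cup\{p\}$ with $q_v>Z^{1/20}$.

The matrices $D=ww^{\mathsf T}$, where $w$ is a standard basis vector or a sum of two distinct ones, form a basis of the symmetric matrices. The discriminant of the characteristic polynomial is, modulo $v$, a non-zero polynomial in $B$ of bounded degree. So we can reach a matrix that is not irregular at $v$ in $O(1)$ steps of the form $B\mapsto B+p^2D$. Hence it suffices to count, for each $D$ and in a slightly larger box, the $B$ that are irregular at some such $v$ while $B+p^2D$ is not.

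Write $\det(xA-B-zD)=\phi(x)-z\psi(x)$. Let $R(B)$ be the resultant of $\phi$ and $\psi$ in degrees $n$ and $n-1$. It is constant on lines parallel to $D$. It is not the zero polynomial, since over $\overline K$ there is a self-adjoint operator with distinct eigenvalues for which $A^{-1}w$ is a cyclic vector. So $R$ vanishes on a proportion $O(Z^{-1/2})$ of the box.

If $B$ is irregular at $v$, then some $xA-B$ has corank at least two over $\overline{\mathbb{F}}_v$, so $v\mid R(B)$. On a line with $R\neq0$, this leaves $O(\log P)$ places $v$. The line is not entirely irregular at the places that we are counting, so each of them gives $O(1)$ residue classes on it. Averaging over segments of length $Z^{1/2}$, we obtain a proportion $O(Z^{-1/20}\log P)$ of the box. So type I is negligible, and Theorem~\ref{thm:upper} is proved. \qed

\section{Our construction}\label{sec:construction}

Let $\mathbb{A}^{2n}$ parametrise tuples $z=(F,h,\Pi_1,\ldots,\Pi_r)$. Here $F$ is monic of degree $n$, $h$ is a scalar, and the $\Pi_j$ are monic of degrees $1,\ldots,1,n-r$. Put $\Pi=\prod\Pi_j$ and $C_z\colon y^2=F(F+h\Pi)$.

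\begin{theorem}\label{thm:notthin}
The set of $z\in K^{2n}$ for which $C_z$ has genus $g$, $\Rank(\Jac(C_z)(K))=r$ and $\Sha(\Jac(C_z)/K)[2]=0$ is not thin in the sense of Serre.
\end{theorem}

\begin{proof}[Deduction of Theorem~\ref{thm:main}]
The map $z\mapsto F(F+h\Pi)$ dominates the space of monic polynomials of degree $2n$, as one sees by splitting the roots into two halves. So the family dominates $\mathcal{H}_g$, and its geometric $\ell$-adic monodromy is open in $\mathrm{Sp}_{2g}(\Z_\ell)$ by \cite{ACa79}. For $z$ outside a thin set, the Galois image on the Tate module equals the generic one \cite[\S10.6]{Ser97}, which forces $\End(\Jac(C_z)_{\overline K})=\Z$. The preimage of a proper closed subset of $\mathcal{H}_g$ is also thin. Now apply Theorem~\ref{thm:notthin}.
\end{proof}

To prove Theorem~\ref{thm:notthin}, we fix a thin set $\Theta$ and find a suitable $z\notin\Theta$.

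\subsection{The fixed places}\label{subsec:fixed}
Enlarge $\Theta$ so that, outside it, $F(F+h\Pi)\Pi$ is separable, $\Pi_r$ is irreducible, and $F$ and $F+h\Pi$ have Galois group $S_n$. By \cite[Theorem 3.5.3]{Ser08}, $\Theta$ is not dense in $\prod K_v^{2n}$ for some finite set of finite places. Choose a $K$-point $z_0=(F_0,h_0,\Pi_1,\ldots,\Pi_r)$ outside its closure. After rescaling $x$, and $\Theta$ with it, we may assume that $z_0$ is integral. This fixes $\Pi$, and we put $\kappa_j=F_0(\beta_j)$.

Let $S_0$ satisfy the conditions on $S$ in \S\ref{subsec:setting}, and let it contain the places just used and those below the prime factors of the $\kappa_j$. For finite $v\in S_0$, put $(F_v,h_v)=(F_0,h_0)$.

By Chebotarev's theorem, choose a finite set $S_1$, disjoint from $S_0$ and larger than it, such that every non-square $S_0$-unit is a non-square at some $v\in S_1$. For $v\in S_1$, let $h_v$ be a uniformiser and let $F_v=\prod_{i=1}^n(x-\theta_i)$. Here the $\theta_i\in\Oh_v$ are distinct modulo $v$, and $\Pi_j(\theta_i)$ is a unit which is a non-square exactly when $i=j$. Such $\theta_i$ exist by Weil's bound for character sums. Put $S=S_0\cup S_1$.

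Choose $\fm$ divisible by high powers of the finite places of $S$. Consider pairs $F$, $G=F+h\Pi$ of degree $n$, with $F\equiv F_v$ and $h\equiv h_v$ modulo $\fm\Oh_v$ for all finite $v\in S$, and with at most one real root each at every real place. For all such pairs, the following hold.
\begin{itemize}
\item After dividing $F$ and $h$ by the leading coefficient of $F$, we get a point $z\notin\Theta$.
\item The spaces $W_F$ and $W_G$ are identified with fixed spaces $W_1$ and $W_2$. By Lemma~\ref{lem:descent}(a), $\prod_{v\in S}U_v$ is a fixed isotropic subgroup $U\subseteq W_1\times W_2$. (At a real place, $U_v$ is the image of $\mathbb{R}^\times$.)
\item The classes $\Pi_j(\theta)$ are independent in $L_f^\times/K^\times L_f^{\times2}$, as we see at any $v\in S_1$, because $r<n$. They lie in $\delta(J(K))$, being the images of the divisors $\{\Pi_j(x)=0,\ y=F(x)\}-(\deg\Pi_j)\infty_+$.
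\end{itemize}
Finally,
\begin{equation}\label{eq:units}
\text{if }u\in\Oh_{K,S}^\times\text{ and }(1,u)\in U,\text{ then }u\in K^{\times2}.
\end{equation}
Indeed, at $v\in S_1$ each root of $F$ is congruent to one root of $G$, and $w$ in Lemma~\ref{lem:local}(b) is a square. So $u$ is a square at every $v\in S_1$. It is then an $S_0$-unit times a square, and hence a square.

The primary data are now fixed. Choose $s$ and $Q$ so large that, for $\#T=s$, the upper bound of Theorem~\ref{thm:upper} is at most one tenth of the lower bound of Proposition~\ref{prop:lower}. This choice does not depend on $S'$ or $\cA$. Then choose $N$ with
\begin{equation}\label{eq:N}
\#\{\text{subgroups of }W_1\times W_2\}\cdot(1-2^{-s})^{N/2}\leq1/10.
\end{equation}

\subsection{Two families of shifts}
For $\sigma\in\{1,2\}$ and $1\leq k\leq N$, choose pairwise disjoint sets $T_{\sigma,k}$ of $s$ places outside $S$. Put $T_\sigma=\bigcup_kT_{\sigma,k}$. For each $v\in T_1\cup T_2$, choose a monic $F_v$ with a twin at $v$ and coprime to $\Pi$ modulo $v$. Choose distinct $h_v^0,h_v^+,h_v^-\in\mathbb{F}_v^\times$ such that $F_v+h\Pi$ is separable modulo $v$ for each of them, and such that
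\begin{equation}\label{eq:node}
h_v^\pm\,\Pi(\theta_1)\prod_{i\geq3}(\theta_1-\theta_i)\quad\text{has quadratic character }\pm1.
\end{equation}
This is possible because $F_v/\Pi$ has at most $2n-2$ critical values modulo $v$.

A \emph{label on side $\sigma$} is a pair $(k,\eps)$ with $1\leq k\leq N$ and $\eps\in\{\pm\}^{T_{3-\sigma}}$. So a label selects one block of its own side, and signs at all places of the other side. Let $Q_1\geq Q$ be large in terms of $n$ and the number of labels. To each label we attach a \emph{shift} $h\in\Oh_K$ such that
\begin{itemize}
\item for finite $v\in S$, we have $h\equiv0$ modulo $\fm\Oh_v$ on side $1$, and $h\equiv h_v$ on side $2$;
\item $h\equiv0\pmod{v^5}$ for $v\in T_{\sigma,k}$, and $h\equiv h_v^0\pmod v$ for the other $v\in T_\sigma$;
\item $h\equiv h_v^{\eps_v}\pmod v$ for $v\in T_{3-\sigma}$;
\item $h\equiv0\pmod v$ for $v\notin S\cup T_1\cup T_2$ with $q_v\leq Q_1$.
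\end{itemize}
The shifts are distinct. We also arrange that, for each $v\notin S\cup T_1\cup T_2$, at most one residue modulo $v$ is taken on both sides. To do so, choose the shifts of side $1$ first, and then those of side $2$ one at a time. At each of the finitely many such places where a common residue already exists, give the new shift that residue. Call $v\notin S\cup T_1\cup T_2$ \emph{linked} if there is a common residue at $v$. All such $v$ with $q_v\leq Q_1$ are linked.

Let $S'$ consist of $T_1$, $T_2$ and the linked places. At a linked place, choose a monic $F_v$ such that $F_v+h\Pi$ is separable modulo $v$ for every shift $h$, and irreducible when $h$ has the common residue. If $q_v\leq Q_1$, all shifts vanish modulo $v$ and this is clear. Otherwise it follows by counting: a proportion $\gg1/n$ of monic polynomials is irreducible, and a proportion $1/q_v$ is inseparable.

Let $F_*$ be monic and congruent to $F_v$ modulo $\fm\fq\Oh_v$ for all finite $v\in S\cup S'$. Take $P$ large and choose $p$. Let $\cA$ be the set of $a$ modulo $p$ for which $a+h$ is a non-zero square for all shifts on side $1$, and a non-square for all shifts on side $2$. By Weil's bound, its density tends to a positive limit.

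Let $H$ run through the polynomials supplied by Proposition~\ref{prop:lower}. Let $h$ be the shift of a label $(k,\eps)$ on side $\sigma$. The polynomials $H+h\Pi$ satisfy the hypotheses of Theorem~\ref{thm:upper}, with $T=T_{\sigma,k}$ and with $\cA+h$ in place of $\cA$. So at most one tenth of them are bad. By averaging, we can fix $H$ such that $H+h\Pi$ is bad for at most one tenth of all labels, and hence for at most one fifth of the labels on each side.

\subsection{Choosing the pair}
Choose $\eps_1\in\{\pm\}^{T_1}$ and $\eps_2\in\{\pm\}^{T_2}$ independently and uniformly at random. Say that \emph{side $\sigma$ succeeds} if, for every isotropic $\cI\subseteq W_\sigma$, there is a $k$ with the following property: the polynomial $H+h\Pi$ of the label $(k,\eps_{3-\sigma})$ is good, and the restriction of $\eps_\sigma$ to $T_{\sigma,k}$ solves $(H+h\Pi,\cI)$.

For at least three fifths of the vectors $\eps_{3-\sigma}$, at least $N/2$ values of $k$ give a good polynomial. Fix such a vector and fix $\cI$. These polynomials do not depend on $\eps_\sigma$. By Lemma~\ref{lem:signs}, each such $k$ works with probability at least $2^{-s}$. The blocks are disjoint, so these events are independent. By \eqref{eq:N}, side $\sigma$ succeeds with probability at least $\frac35\cdot\frac9{10}>\frac12$. Hence we can fix $(\eps_1,\eps_2)$ for which both sides succeed.

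First use side $2$ with the isotropic group $\cI_2=\{w:(1,w)\in U\}$. We obtain a block $T_{2,k_2}$ and a good polynomial $G$. Put $\Sigma_2=\Sigma(G,\eps_2|_{T_{2,k_2}})$. Both $U$ and the image of $\Sigma_2$ in $W_2$ are isotropic. Therefore so is
\[
\cI_1=\{w\in W_1:(w,\alpha')\in U\text{ for some }\alpha'\in\Sigma_2\}.
\]
Now use side $1$ with $\cI_1$. We obtain a block $T_{1,k_1}$ and a good polynomial $F$. Put $\Sigma_1=\Sigma(F,\eps_1|_{T_{1,k_1}})$. The pair $(F,G)$ is of the kind considered in \S\ref{subsec:fixed}, so $C\colon y^2=FG$ is isomorphic to some $C_z$ with $z\notin\Theta$.

\subsection{Computing the rank}
We show that the $\Pi_j(\theta)$ generate $\Sel(FG)$. Let $(\alpha,\alpha')\in L_F^\times\times L_G^\times$ represent a class in this group. We describe it at each $v\notin S$, up to a factor in $K_v^\times$, using Lemma~\ref{lem:local}. Note that $F$ and $G$ are coprime modulo $v$ unless $v$ is linked or is one of the $v_j$.
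\begin{itemize}
\item \emph{$v\in T_{1,k_1}$.} Here $G$ is separable modulo $v$ and $F$ has a twin. The number $w$ is congruent to the expression \eqref{eq:node} with sign $\eps_{1,v}$. So $\alpha\in\cL_v^{\eps_{1,v}}$ and $\alpha'$ is even. The case $v\in T_{2,k_2}$ is symmetric.
\item \emph{$v$ is linked and $F\equiv G$.} Then $v$ is inert in both fields, and the valuations of $\alpha$ and $\alpha'$ have the same parity. A factor in $K_v^\times$ makes both even.
\item \emph{$v=p$.} Substitute $x=x_0+1/t$, where $x_0\in\Oh_p$ and $F(x_0)G(x_0)$ is a unit. Let $a$ and $b$ be the coefficients of $x^{n-1}$ in $F$ and $G$. The only congruent roots in $t$ are $-p^2/a$ and $-p^2/b$, up to $O(p^4)$. Their difference has valuation $2$, and $w\equiv ab$ is a non-square by the choice of $\cA$. So $(\alpha,\alpha')$ is even.
\item \emph{$v=v_j$.} The polynomials have exactly one common root modulo $v$, and it is simple for both. The valuations of $(\alpha,\alpha')$ at the two corresponding primes have the same parity, and all others are even. The element $\Pi_j(\theta)$ has valuation $1$ at these two primes, and even valuation at all other primes outside $S$. Multiplying by it if necessary, we may assume that $(\alpha,\alpha')$ is even at $v_j$.
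\item \emph{All other $v$.} Since $F$ and $G$ are good and coprime modulo $v$, the order $\Oh_v[x]/(FG)$ is maximal. So $(\alpha,\alpha')$ is even.
\end{itemize}
Only the parities of the valuations of the local factors matter, and almost all of these factors can be taken to be units. As $\Oh_{K,S}$ is principal, a single element of $K^\times$ serves at all $v\notin S$. So, modulo $K^\times$ and the $\Pi_j(\theta)$, we have $(\alpha,\alpha')\in\Sigma_1\times\Sigma_2$, with image in $U$.

The image of $\alpha$ lies in $\cI_1$, so $\alpha$ comes from $\Oh_{K,S}^\times$. Dividing the pair by this $S$-unit, we may assume that $\alpha=1$. Then the image of $\alpha'$ lies in $\cI_2$, so $\alpha'$ also comes from $\Oh_{K,S}^\times$. By \eqref{eq:units}, it is trivial.

Thus $\Sel(FG)=\delta(J(K))$, with basis $\Pi_1(\theta),\ldots,\Pi_r(\theta)$. By Lemma~\ref{lem:descent}, the rank of $J(K)$ is $r$ and $\Sha(J/K)[2]=0$. This proves Theorem~\ref{thm:notthin}. \qed

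\section{A question about larger ranks}\label{sec:question}

Realising every rank in a fixed genus would show that ranks are unbounded in a fixed dimension, which is not known. The families over $\Q(T)$ in \cite{CIMP26} suggest a nearer target, which we do not reach.

\begin{question}
Does $\mathcal{R}(K,g)$ contain every $r$ with $g<r\leq4g+4$?
\end{question}

Our points come from the factors of $G-F$, so there are at most $g$ of them. Forcing many more points confines $F$ or $G$ to a set that is smaller than the full box by a power of the height. Theorem~\ref{thm:upper} gives no information about such sets.

\end{document}
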